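# Border rank is NP-hard, already for three slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that computing the border rank of a tensor is NP-hard, even for integer tensors of format $3\times N\times N$. For the same format, real border rank is $\exists\mathbb R$-hard, and tensor rank over any field is as hard as solving polynomial systems over that field. The results on rank answer a question of Koiran. The main reduction is from four-dimensional matching, which we state in the terms used for replica placement in multitrees by Mills, Chandrasekaran and Mittal.

## 1. Introduction

The *rank* $R_K(T)$ of a three-way tensor is the least number of decomposable tensors over $K$ that sum to $T$. For $K=\mathbb R$ or $\mathbb C$, the *border rank* $\underline R_K(T)$ is the least $r$ such that $T$ is a limit of tensors of rank at most $r$ over $K$. For rational $T$ we have $\underline R_{\mathbb C}\le \underline R_{\mathbb R}\le R_{\mathbb Q}$.

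### Previous results

Håstad [Hå] proved that rank is NP-hard over $\mathbb Q$ and over finite fields, and Hillar and Lim [HL] extended this to $\mathbb R$ and $\mathbb C$. Shitov [Sh] and Schaefer and Štefankovič [SŠ] showed that computing rank is equivalent to solving polynomial systems. Rank is also hard to approximate [Sw, BIJL]. Two questions have, to my knowledge, remained open.

* **Is border rank NP-hard?** Hardness is known for border completion rank [BIJL], and for slice rank, minrank and general orbit closure containment [BILPS]. The complexity of border rank itself is recorded as open in [BILPS].
* **Is rank NP-hard for a bounded number of slices?** Koiran [Ko] asks this for three or four slices.

Two slices are easy over $\mathbb C$: the rank is read off the Kronecker form [Ja], and the border rank is the largest flattening rank.

### New results

**Theorem 1.** Given an integer tensor $T$ of format $3\times N\times N$ and an integer $r$, it is NP-hard to distinguish $R_{\mathbb Q}(T)\le r$ from $\underline R_{\mathbb C}(T)>r$. In particular, complex and real border rank are NP-hard.

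**Theorem 2.** For the same inputs, deciding whether $\underline R_{\mathbb R}(T)\le r$ is $\exists\mathbb R$-hard.

**Theorem 3.** Let $K$ be any field, and let inputs have coefficients in its prime field. Deciding whether a $3\times N\times N$ tensor has rank at most $r$ over $K$ is polynomial-time equivalent to deciding whether a polynomial system is solvable over $K$. In particular, it is NP-hard.

### Method and credits

Mills, Chandrasekaran and Mittal [MCM] obtain hardness with a constant number of roots by overlaying trees, one for each colour of an edge colouring, on a common set of leaves. Each internal node sees a placement of replicas only through its *failure number*, the number of replicas below it. The hard task is to avoid failure number two.

Our reduction is from four-dimensional matching, which can be stated in the same terms. We replace each middle node by a Kronecker pencil, the common leaves by a shared vector space, and the placement by a subspace. Failure numbers become dimensions of intersections. We then show that a limit of short decompositions forces every failure number to equal one.

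That step uses Strassen's lower bound [St] in its Koszul form [LO], the $(210)$ test of border apolarity [BB, CHL], and an endomorphism count in the spirit of the 111-algebra [JLP]. Tight bounds of Strassen's type were used to locate decompositions in [Ko, KMW].

In Sections 2–6, $K$ is $\mathbb Q$, $\mathbb R$ or $\mathbb C$.

## 2. From placements to subspaces

Consider a multitree with four roots, called *colours*. Each root has $q$ children, called *middle nodes*. Each leaf has exactly one parent of each colour. A *placement* is a set of leaves. It is *perfect* if every middle node has failure number exactly one.

Finding a perfect placement is four-dimensional matching. Its hardness is classical, and also follows from the construction in [MCM].

**Lemma 4.** Deciding whether a perfect placement exists is NP-hard, even if there are at least two leaves and every middle node has a child.

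*Proof.* Independent set is NP-hard in cubic planar bridgeless graphs [Mo], and such graphs can be 3-edge-coloured in polynomial time (see [MCM]). Take such a graph with $2q$ vertices and a target size $1\le\rho\le q$.

Its edges are the middle nodes of the first three colours. The fourth colour has middle nodes $1,\dots,q$. For each vertex $v$ and each $i\le\rho$, create a leaf below $i$ and the three edges at $v$. For each triple of differently coloured edges and each $i>\rho$, create a leaf below $i$ and that triple.

A perfect placement has $\rho$ leaves of the first kind, and these give an independent set. Conversely, an independent set of size $\rho$ misses $q-\rho$ edges of each colour, and leaves of the second kind can cover those. ∎

An *arrangement* is a space $D$ of dimension $d$ with nonzero subspaces $U_1,\dots,U_{2k}$ such that the sum
$$\sum_j (1,j)\otimes U_j\subseteq K^2\otimes D$$
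is direct. The *failure numbers* of a subspace $S\subseteq D$ are $\sigma_j=\dim(S\cap U_j)$. Directness gives
$$\sum_j\sigma_j\le 2\dim S. \tag{1}$$
In particular, $\sum_j\dim U_j\le2d$ and $k\le d$. A *transversal* is a $k$-dimensional subspace whose failure numbers are all positive.

Put $u_1=(1,0)$, $u_2=(0,1)$, $u_3=(1,1)$ and $u_4=(1,-1)$. Then
$$\text{for } j_1<j_2<j_3<j_4,\text{ the four vectors }(1,j_\chi)\otimes u_\chi\text{ are independent.}\tag{2}$$
Indeed, a relation with coefficients $c_\chi$ gives
$$c_3(j_3-j_1)+c_4(j_4-j_1)=0,\qquad c_3(j_3-j_2)-c_4(j_4-j_2)=0.$$
This system has negative determinant, so $c_3=c_4=0$, and then $c_1=c_2=0$.

Given a multitree as in Lemma 4, number its middle nodes $1,\dots,4q$ colour by colour. Let $H$ be the set of leaves, $H_j$ the set of children of $j$, and $\chi(j)$ the colour of $j$. Define
$$D=K^2\otimes K^H,\qquad U_j=u_{\chi(j)}\otimes K^{H_j},\qquad k=2q. \tag{3}$$
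Applying (2) at each leaf shows that this is an arrangement.

**Lemma 5.** A perfect placement $P$ gives the transversal $K^2\otimes K^P$ of (3). Conversely, if (3) has a transversal, then a perfect placement exists.

*Proof.* The first claim is clear. Let $S$ be a transversal and order the leaves. Let $S_h\subseteq K^2$ consist of the $h$-components of those vectors of $S$ whose earlier components vanish. Then $\sum_h\dim S_h=2q$.

For each $j$, choose a nonzero vector of $S\cap U_j$ and assign $j$ to the leaf $h$ of its first nonzero component. Then $h\in H_j$ and $u_{\chi(j)}\in S_h$. A leaf with $\dim S_h=0,1,2$ therefore receives at most $0,1,4$ nodes, respectively.

All $4q$ nodes are assigned. So exactly $q$ leaves have $S_h\neq0$, and each of them receives all four of its parents. These leaves form a perfect placement. ∎

## 3. The tensor of an arrangement

Fix an arrangement. Put $L=9d^2$, and let $m>L$. Write $\mathcal P_m$ for the polynomials in $t$ of degree less than $m$.

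Call a subspace $V\subseteq\mathcal P_m$ *separated* if the sum $V+tV+\dots+t^{L-1}V$ is direct in $K[t]$. Equivalently, independent elements of $V$ satisfy no nontrivial linear relation with polynomial coefficients of degree less than $L$. Subspaces of separated spaces are separated.

Choose an embedding of each $U_j$ into $\mathcal P_m$ with separated image, and identify $U_j$ with that image. We will often use the implication
$$f\in U_j\ \text{ and }\ tf\in U_j\quad\Longrightarrow\quad f=0. \tag{4}$$

Take copies $C_1,\dots,C_{2k}$ of $\mathcal P_m$ and glue each $C_j$ to $D$ along $U_j$. Explicitly, write $C_j=U_j\oplus N_j$ and put
$$C=D\oplus N_1\oplus\dots\oplus N_{2k}.$$
Let $[f]_j\in C_j$ be the copy of $f\in\mathcal P_m$. Let $\pi_j:C\to\mathcal P_m/U_j$ send $[f]_j$ to the class $\bar f$, and kill $D$ and every $C_i$ with $i\ne j$. We also apply $\pi_j$ to the $C$-factor of tensors.

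Let $A$ have basis $e,a,b$. Put $a_j=a+jb$ and $A_j=\langle e,a_j\rangle$. For $f\in\mathcal P_{m-1}$ define
$$w_j(f)=e\otimes[tf]_j-a_j\otimes[f]_j\in A\otimes C.$$
Set
$$W_j=w_j(\mathcal P_{m-1}),\qquad W=\sum_jW_j,\qquad n=2k(m-1),\qquad r=n+k.$$

Let $T\in A\otimes C\otimes K^n$ be the tensor whose $n$ components in $A\otimes C$ are the $w_j(t^i)$ with $0\le i\le m-2$. Since $\dim A=3$, it has three slices. Its rank is the least number of decomposable elements of $A\otimes C$ whose span contains $W$.

Call a polynomial *split* if it has degree $m-1$ and $m-1$ distinct roots in $K$.

**Proposition 6.** Let $S$ be a transversal, and let $0\ne s_j\in S\cap U_j$ for each $j$. If every $s_j$ is split, then $R_K(T)\le r$. If $K\in\{\mathbb R,\mathbb C\}$ and every $s_j$ is a limit of split polynomials, then $\underline R_K(T)\le r$.

*Proof.* Suppose $s_j$ is split. The polynomials $f_\lambda=s_j/(t-\lambda)$, for the roots $\lambda$ of $s_j$, form a basis of $\mathcal P_{m-1}$, and
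$$w_j(f_\lambda)=e\otimes[s_j]_j+(\lambda e-a_j)\otimes[f_\lambda]_j.$$
Thus $W$ lies in the span of $e\otimes S$ and $n$ further decomposable elements.

For the second claim, choose $g_j\in GL(\mathcal P_m)$ arbitrarily close to the identity with $g_j^{-1}s_j$ split. Replace $[\,\cdot\,]_j$ by $[g_j(\cdot)]_j$ in the definition of $w_j$. The resulting tensor is arbitrarily close to $T$, and it has rank at most $r$ by the same computation. ∎

The main step is the converse.

**Proposition 7.** Let $K\in\{\mathbb R,\mathbb C\}$. If $\underline R_K(T)\le r$, then the arrangement has a transversal over $K$.

## 4. Proof of Proposition 7

### 4.1 The Koszul flattening

Define $\kappa:A\otimes A\otimes C\to\Lambda^2A\otimes C$ by wedging the first two factors. Write $\alpha\wedge x=\kappa(\alpha\otimes x)$ and $A\wedge W=\kappa(A\otimes W)$.

**Lemma 8.**

(a) The sum $W_1+\dots+W_{2k}+A\otimes D$ is direct, and $\dim W=n$.

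(b) $\dim(A\wedge W)=2r$.

(c) If $x\in A\otimes C$ and $A\wedge x\subseteq A\wedge W$, then $x\in W+e\otimes D$.

*Proof.* (a) Suppose $\sum_jw_j(f_j)\in A\otimes D$. Applying $\pi_j$ gives $f_j,tf_j\in U_j$, so $f_j=0$ by (4).

(b) We have
$$e\wedge w_j(f)=-(e\wedge a_j)\otimes[f]_j,\qquad a_j\wedge w_j(f)=-(e\wedge a_j)\otimes[tf]_j, \tag{5}$$
$$b\wedge w_j(f)=-(e\wedge b)\otimes[tf]_j+(a\wedge b)\otimes[f]_j.$$
Hence $A\wedge W$ consists of the elements
$$\sum_j\Big((e\wedge a_j)\otimes[g_j]_j-(e\wedge b)\otimes[tf_j]_j+(a\wedge b)\otimes[f_j]_j\Big) \tag{6}$$
with $g_j\in\mathcal P_m$ and $f_j\in\mathcal P_{m-1}$.

Suppose (6) lies in $\Lambda^2A\otimes D$. The vectors $e\wedge a_j$, $e\wedge b$, $a\wedge b$ form a basis of $\Lambda^2A$, so applying $\pi_j$ gives $g_j,tf_j,f_j\in U_j$. Thus $f_j=0$, and
$$(A\wedge W)\cap(\Lambda^2A\otimes D)=\sum_j(e\wedge a_j)\otimes U_j. \tag{7}$$
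This sum is direct by the definition of an arrangement. So (6) vanishes only when all $f_j$ and $g_j$ vanish. The dimension is therefore $2k(2m-1)=2r$.

(c) Fix $j$ and write $\pi_jx=e\otimes c_0+a_j\otimes c_1+b\otimes c_2$. Use the basis $e\wedge a_j,\ e\wedge b,\ a\wedge b$. By (6), the last two coefficients of any element of $\pi_j(A\wedge W)$ have the form $(-\overline{tf},\bar f)$ with $f\in\mathcal P_{m-1}$. For the images of $e\wedge x$, $a_j\wedge x$ and $b\wedge x$, these coefficients are
$$(c_2,0),\qquad(0,c_2),\qquad(-c_0,-c_1).$$

The first pair gives $c_2=-\overline{tf}$ with $f\in U_j$. The second gives $c_2=\bar g$ with $tg\in U_j$. Thus $u=g+tf\in U_j$, and
$$(tg)-t\,u+t^2f=0.$$
Separation forces $f=0$, so $c_2=0$. The third pair now says that $\pi_jx=\pi_jw_j(f_j)$ for some $f_j$.

After subtracting $\sum_jw_j(f_j)$, we may assume $x\in A\otimes D$. By (7), both $a\wedge x$ and $b\wedge x$ lie in $(e\wedge A)\otimes D$. Hence the $b$- and $a$-coefficients of $x$ vanish. ∎

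### 4.2 What survives in a limit

**Lemma 9.** If $\underline R_K(T)\le r$, there are $r$-dimensional spaces
$$E\subseteq A\otimes C,\qquad Z\subseteq A\otimes E,\qquad \mathcal X\subseteq\operatorname{End}(E)$$
such that $W\subseteq E$, $\kappa(Z)=0$, and $(1\otimes X)Z\subseteq Z$ for all $X\in\mathcal X$.

*Proof.* By Lemma 8(a), $r\le\dim(A\otimes C)$. So the components of any tensor of rank at most $r$ lie in a space $E$ with a basis of exactly $r$ decomposable elements $x_i=\alpha_i\otimes c_i$. For such a tensor, take $Z=\langle\alpha_i\otimes x_i:1\le i\le r\rangle$, and let $\mathcal X$ be the maps that are diagonal in this basis.

Now let $T_\nu\to T$ with $R_K(T_\nu)\le r$, and take such spaces $E_\nu,Z_\nu,\mathcal X_\nu$. Choose linear isometries $K^r\to E_\nu$. Use them to regard $Z_\nu$ as a subspace of $A\otimes K^r$ and $\mathcal X_\nu$ as a subspace of $\operatorname{End}(K^r)$.

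By compactness, along a subsequence the isometries converge and both subspaces converge in their Grassmannians. All the required conditions are closed, so they hold in the limit. ∎

### 4.3 The cost of a wrong failure number

For $V\subseteq\mathcal P_m$ define
$$\Phi(V)=\{\varphi\in\operatorname{End}(\mathcal P_m):\ \varphi(V)=0,\ \ \varphi(tf)-t\varphi(f)\in V\text{ for all }f\in\mathcal P_{m-1}\}.$$

**Lemma 10.** If $V$ is separated and has dimension $\sigma$, then
$$\dim\Phi(V)\le\begin{cases}1&\text{if }\sigma=0,\\ m-1&\text{if }\sigma=1,\\ \sigma(m-1)-L&\text{if }\sigma\ge2.\end{cases}$$

*Proof.* Map $\varphi$ to $(\psi_0,\dots,\psi_{m-2})\in V^{m-1}$, where $\psi_i=\varphi(t^{i+1})-t\varphi(t^i)$.

If every $\psi_i$ vanishes, then $\varphi(t^i)=t^i\varphi(1)$ for all $i$. Taking $i=m-1$ shows that $\varphi(1)$ is constant. So $\varphi$ is a scalar, and it is zero if $V\ne0$. This proves the first two bounds, and it shows that the map is injective for $\sigma\ge1$.

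Let $\sigma\ge2$. Choose independent $v,v'\in V$ with $\delta=\deg v\ge\deg v'$. The relation $v'\cdot v-v\cdot v'=0$ and separation give $\delta\ge L$. Consider the $L$-dimensional space of sequences $\psi_i=\lambda_iv'$ in which the scalar $\lambda_i$ is zero unless $\delta-L\le i<\delta$. It suffices to show that no nonzero sequence of this kind comes from a map $\varphi\in\Phi(V)$.

Suppose one does. Then $\varphi(f)=f\varphi(1)+v'\Lambda(f)$, where $\Lambda$ is the linear map given by
$$\Lambda(t^s)=\sum_{i<s}\lambda_it^{s-1-i}.$$
From $\varphi(v')=0$ we get $\varphi(1)=-\Lambda(v')$. Then $\varphi(v)=0$ reads
$$v'\Lambda(v)-v\Lambda(v')=0.$$
Both $\Lambda(v)$ and $\Lambda(v')$ have degree less than $L$, so separation gives $\Lambda(v)=0$. But if $i_0$ is the least index with $\lambda_{i_0}\ne0$, then $\Lambda(v)$ has degree exactly $\delta-1-i_0\ge0$. This is a contradiction. ∎

### 4.4 Completing the proof

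Take $E,Z,\mathcal X$ from Lemma 9.

**Step 1: the limit determines a subspace $S$.** By Lemma 8(b),
$$2r=\dim(A\wedge W)\le\dim(A\wedge E)\le3r-\dim Z=2r.$$
So $A\wedge E=A\wedge W$, and $Z$ is the whole kernel of $\kappa$ on $A\otimes E$. By Lemma 8(a) and (c),
$$E=W\oplus(e\otimes S)$$
for some $S\subseteq D$ of dimension $k$. Put $V_j=S\cap U_j$ and $\sigma_j=\dim V_j$. We will show that every $\sigma_j$ equals one.

Since $Z$ is the whole kernel, every $X\in\mathcal X$ satisfies
$$e\wedge x=a_j\wedge y\quad\Longrightarrow\quad e\wedge Xx=a_j\wedge Xy\qquad(x,y\in E). \tag{8}$$

**Step 2: elements of $E$.** Write $x\in E$ as $\sum_iw_i(f_i)+e\otimes s$ with $s\in S$.

If $x\in e\otimes C$, then $\sum_ia_i\otimes[f_i]_i=0$. Applying $\pi_i$ gives $f_i\in U_i$, and the definition of an arrangement then gives $f_i=0$. Hence $E\cap(e\otimes C)=e\otimes S$.

Fix $j$. In the basis $e,a_j,b$, the coefficients of $x$ are
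$$s+\sum_i[tf_i]_i,\qquad-\sum_i[f_i]_i,\qquad-\sum_i(i-j)[f_i]_i.$$
Put $E_j=E\cap(A_j\otimes C)$. If $x\in E_j$, the last coefficient vanishes, so $f_i\in U_i$ for all $i\ne j$. This has three consequences.

1. $\dim E_j-\dim W_j\le k+\sum_i\dim U_i\le3d$.
2. The $a_j$-coefficient of every $x\in E_j$ lies in $C_j+D$.
3. If the $e$-coefficient of $x\in E_j$ also lies in $C_j+D$, then $x\in W_j+e\otimes S$. Indeed, $tf_i\in U_i$ for $i\ne j$, so $f_i=0$ by (4).

**Step 3: a large subspace of $\mathcal X$.** Let $X\in\mathcal X$. By (8) with $y=0$, it preserves $E\cap(e\otimes C)=e\otimes S$.

By (5), $e\wedge w_j(t^{i+1})=a_j\wedge w_j(t^i)$ for $0\le i\le m-3$. Apply (8) and compare coefficients. For each $j$ we obtain vectors $p_0,\dots,p_{m-1}\in C$ with
$$Xw_j(t^i)=e\otimes p_{i+1}-a_j\otimes p_i\qquad(0\le i\le m-2). \tag{9}$$
In particular, $XW_j\subseteq E_j$.

Let $\mathcal X_0$ consist of those $X\in\mathcal X$ that vanish on $e\otimes S$ and satisfy $Xw_j(t^{m-2})\in W_j$ for every $j$. By consequence 1, these are at most $k^2+2k\cdot3d\le7d^2$ linear conditions. So
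$$\dim\mathcal X_0\ge n+k-7d^2. \tag{10}$$

**Step 4: $\mathcal X_0$ embeds in $\bigoplus_j\Phi(V_j)$.** Let $X\in\mathcal X_0$ and fix $j$. In (9) we have $p_{m-1}\in C_j$ by the definition of $\mathcal X_0$. The other $p_i$ lie in $C_j+D$ by consequence 2.

Consequence 3 then gives $Xw_j(t^i)=w_j(g_i)+e\otimes s_i$ with $g_i\in\mathcal P_{m-1}$ and $s_i\in S$. Thus $p_i=[g_i]_j$ for $i\le m-2$, so every $p_i$ lies in $C_j$. It follows that
$$s_i=p_{i+1}-[tg_i]_j\in S\cap C_j=V_j.$$
Define $\varphi_j\in\operatorname{End}(\mathcal P_m)$ by $[\varphi_j(t^i)]_j=p_i$. We have just shown that $\varphi_j(tf)-t\varphi_j(f)\in V_j$ for all $f\in\mathcal P_{m-1}$.

Let $v\in V_j$, and write $v=f-tg$ with $f,g\in\mathcal P_{m-1}$. By (5),
$$e\wedge w_j(f)=a_j\wedge\big(w_j(g)+e\otimes v\big).$$
Using (8), (9) and $X(e\otimes v)=0$, we get $\varphi_j(f)=\varphi_j(tg)$. Hence $\varphi_j(v)=0$, and $\varphi_j\in\Phi(V_j)$.

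The maps $\varphi_j$ depend linearly on $X$. They determine $X$ on $W$, and hence on all of $E$.

**Step 5: counting.** By (1), $\sum_j\sigma_j\le2k$. Suppose that not every $\sigma_j$ equals one. If some $\sigma_j\ge2$, Lemma 10 gives
$$\sum_j\dim\Phi(V_j)\le(m-1)\sum_j\sigma_j+2k-L\le n+2k-L.$$
Otherwise $\sum_j\sigma_j\le2k-1$, and the same final bound holds because $m-1\ge L$.

Comparing with (10) gives $L\le7d^2+k\le8d^2$, which contradicts $L=9d^2$. So $S$ is a transversal. ∎

## 5. Proof of Theorem 1

Take an instance of Lemma 4 and its arrangement (3). Partition $\{1,\dots,L|H|\}$ into sets $I_h$ of size $L$, one for each leaf $h$. Put
$$p_h(t)=\prod_{h'\ne h}\ \prod_{\lambda\in I_{h'}}(t-\lambda),\qquad m=L(|H|-1)+1. \tag{11}$$
Each $p_h$ is split over $\mathbb Q$.

The $p_h$ form a basis of a separated space. Indeed, if $\sum_hf_hp_h=0$ with $\deg f_h<L$, then $f_h$ vanishes at the $L$ points of $I_h$, so $f_h=0$.

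Embed $U_j$ in $\mathcal P_m$ by sending $u_{\chi(j)}\otimes h$ to $p_h$ for $h\in H_j$, and form $T$ and $r$. All dimensions and bit lengths are polynomial, and $T$ is computed by rational linear algebra.

If there is a perfect placement, its transversal contains a vector $u_{\chi(j)}\otimes h$ of each $U_j$. Proposition 6 gives $R_{\mathbb Q}(T)\le r$. If there is none, Lemma 5 and Proposition 7 give $\underline R_{\mathbb C}(T)>r$.

Clearing denominators and padding with zeros gives an integer tensor of format $3\times N\times N$ with the same ranks and border ranks. ∎

By Lemma 8(b), $r$ is exactly the Koszul lower bound $\frac12\dim(A\wedge W)$. So it is NP-hard even to decide whether this efficiently computable bound is attained.

## 6. Proof of Theorem 2

It is $\exists\mathbb R$-hard to decide whether a system of integer quadratic forms in $\nu$ variables has a common nonzero real zero [Sc]. Equivalently, we are given a rationally defined space $M$ of real symmetric $\nu\times\nu$ matrices and ask whether it contains a matrix of rank one. We may assume $M\ne0$ and $\nu\ge2$. The following encoding is in the spirit of Reineke [Re].

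**The arrangement.** Number the $2\times2$ submatrices of $Y\in M$ by $i=1,\dots,q-1$, and let $\alpha_i(Y),\beta_i(Y)\in\mathbb R^2$ be the rows of the $i$th one. Put $M_i=\mathbb R^2$ for $i<q$ and $M_q=M$. Regard $\alpha=(\alpha_i)$ and $\beta=(\beta_i)$ as maps $M\to\bigoplus_{i<q}M_i$.

Let $D_i=\mathbb R^2\otimes M_i$, $D=\bigoplus_iD_i$ and $k=2q$. Set $U_{4(i-1)+\chi}=u_\chi\otimes M_i$, except for the last two subspaces, which are
$$U_{4q-1}=\{u_3\otimes Y+u_1\otimes\alpha(Y):Y\in M\},\qquad U_{4q}=\{u_4\otimes Y+u_1\otimes\beta(Y):Y\in M\}.$$
This is an arrangement: apply (2) first to the $D_q$-component of a relation, and then to the other components.

**A transversal gives a rank-one matrix.** Let $S$ be a transversal. Consider the spaces $S\cap D_i$ for $i<q$, together with the projection of $S$ to $D_q$. Each contains nonzero vectors $u_\chi\otimes y_\chi$ for $\chi=1,\dots,4$, so each has dimension at least two. Their dimensions sum to at most $2q$.

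Hence each has dimension exactly two, which forces its four vectors $y_\chi$ to be proportional. The same count shows that
$$S\cap\bigoplus_{i<q}D_i=\bigoplus_{i<q}\mathbb R^2\otimes x_i$$
for some nonzero $x_i\in M_i$.

Moreover, $S$ contains the elements of the last four subspaces that belong to a single nonzero $Y\in M$. It therefore contains $u_1\otimes\alpha(Y)$ and $u_1\otimes\beta(Y)$. So $\alpha_i(Y),\beta_i(Y)\in\mathbb Rx_i$ for all $i<q$, and $Y$ has rank one.

**A rank-one matrix gives a transversal.** If $Y\in M$ has rank one, such vectors $x_i$ exist, and $\mathbb R^2\otimes\langle x_1,\dots,x_{q-1},Y\rangle$ is a transversal. Scale $Y$ to have trace one. Its entries $Y_1,\dots,Y_{\nu^2}$ then have absolute value at most one.

**The embeddings.** Take polynomials $p_0,\dots,p_{\nu^2}$ as in (11), with $m=L\nu^2+1$. Embed each of the last four subspaces by
$$Y\mapsto\operatorname{tr}(Y)\,p_0+\varepsilon\sum_{h\ge1}Y_hp_h.$$
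Choose a positive rational $\varepsilon$ of polynomial bit length such that $\varepsilon\sum_{h\ge1}|p_h|<|p_0|$ at all points $\lambda\pm\frac12$, where $\lambda$ is a root of $p_0$. The image is separated. Every rank-one $Y$ of trace one maps to a split polynomial, because its image changes sign on each interval $[\lambda-\frac12,\lambda+\frac12]$.

Embed each remaining subspace by $(x,y)\mapsto xp_0+yp_0'$, where $p_0'$ is the derivative. The image is separated, since $p_0$ and $p_0'$ are coprime and $\deg p_0\ge L$. The function $p_0'/p_0=\sum_\lambda1/(t-\lambda)$ takes each nonzero real value at $m-1$ distinct real points. So $xp_0+yp_0'$ is split whenever $x\ne0$, and it is a limit of split polynomials otherwise.

By Propositions 6 and 7, $\underline R_{\mathbb R}(T)\le r$ if and only if $M$ contains a rank-one matrix. Clear denominators and pad as before. ∎

## 7. Proof of Theorem 3

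The construction above needs many directions $a_j$ and many distinct roots, which small fields lack. Here we use only three directions, redefining $(a_1,a_2,a_3)=(a,b,a+b)$. Each direction carries one layer, and the three layers share a single unknown.

The condition $R_K(T)\le r$ is a polynomial system, so only the converse reduction needs proof. We use two known facts.

* **Completion** [Sh]. Solvability of polynomial systems over $K$ reduces in polynomial time to deciding whether a partial matrix has a completion of rank at most three over $K$.
* **Substitution** (standard; see [HK, Hå]). Adjoin $s$ linearly independent rank-one slices to a tensor, in one direction. The new rank is $s$ plus the least rank obtainable from the old tensor by adding linear combinations of the new slices to its old slices.

**Step 1: rank and diagonalizability.** Let $V=V_1\oplus V_2\oplus V_3$ and $X\in\operatorname{End}(V)$. Let $T(X)\in A\otimes V\otimes V^*$ be the tensor of the injective map
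$$v\mapsto e\otimes Xv+\sum_{\chi=1}^3a_\chi\otimes v_\chi.$$
Its rank is at least $\dim V$, with equality exactly when the image is spanned by decomposable elements. The image of $v\ne0$ is decomposable exactly when $v$ is an eigenvector of $X$ lying in a single $V_\chi$. So equality holds if and only if $X$ is block diagonal with three blocks that are diagonalizable over $K$.

Given subspaces $\mathcal L,\mathcal R\subseteq V$, adjoin the slices $e\otimes\ell$ for $\ell$ in a basis of $\mathcal L$. In the other direction, adjoin the slices $e\otimes\xi$ for $\xi$ in a basis of $\mathcal R^\perp$. The first factor is still $A$. By two substitutions, the new tensor has rank
$$\dim\mathcal L+\operatorname{codim}\mathcal R+\min\{R_K(T(X+B)):B\mathcal R\subseteq\mathcal L\}. \tag{12}$$

**Step 2: sharing an unknown.** Suppose we are given $X_\chi\in\operatorname{End}(V_\chi)$, surjections $R_\chi:V_\chi\to F$, and maps $L_\chi:F'\to V_\chi$ with $L_1$ and $L_2$ injective. Take $X=X_1\oplus X_2\oplus X_3$ and
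$$\mathcal R=\{v:R_1v_1=R_2v_2=R_3v_3\},\qquad\mathcal L=\{(L_1y,L_2y,L_3y):y\in F'\}.$$
We claim that a block diagonal $B$ maps $\mathcal R$ into $\mathcal L$ if and only if $B_\chi=L_\chi\Omega R_\chi$ for a single map $\Omega:F\to F'$.

The "if" direction is clear. Conversely, for $v\in\mathcal R$ write $B_\chi v_\chi=L_\chi y(v)$, where $y$ is linear. If all $R_\chi v_\chi$ vanish, then $y(v_1,0,0)=0$ because $L_2$ is injective, and $y(0,v_2,v_3)=0$ because $L_1$ is injective. So $y(v)=\Omega R_1v_1$ for some $\Omega$. Every $v_\chi$ extends to an element of $\mathcal R$, which proves the claim.

Consequently, the rank (12) is at most $\dim\mathcal L+\operatorname{codim}\mathcal R+\dim V$ if and only if some $\Omega$ makes all three matrices
$$Y_\chi(\Omega)=X_\chi+L_\chi\Omega R_\chi$$
diagonalizable.

**Step 3: encoding completion.** Given a partial matrix $M$, form the partial matrix
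$$Y=\begin{pmatrix}0&P&M\\0&I_3&Q\\0&0&0\end{pmatrix},$$
with $P$ and $Q$ unspecified. A completion is diagonalizable exactly when it is idempotent, that is, when $M=PQ$. So $M$ has a completion of rank at most three if and only if $Y$ has a diagonalizable completion.

Let $Y$ have size $\nu$. Its completions are the matrices
$$Y_0+[\Delta_1z_1\mid\dots\mid\Delta_\nu z_\nu],\qquad z_i\in K^\nu,$$
for a fixed matrix $Y_0$ and diagonal $0/1$ matrices $\Delta_i$.

Let $\ell_i$ be the $i$th prime. Let $\Gamma_i$, acting on $G_i$, be the companion matrix of $1+t+\dots+t^{\ell_i-1}$. By Euclid's algorithm, these polynomials are pairwise coprime over every field. Put
$$G=\bigoplus_{i\le\nu}G_i,\qquad\Gamma=\bigoplus_{i\le\nu}\Gamma_i,\qquad F=G\oplus G,\qquad F'=K^\nu\otimes F.$$

*The first two layers.* Define idempotents on $F$ by $\Pi_1(x,y)=(x-y,0)$ and $\Pi_2(x,y)=(0,y-\Gamma x)$. For $\chi=1,2$, take $V_\chi=F'\oplus F$ and
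$$Y_\chi(\Omega)=\begin{pmatrix}1\otimes\Pi_\chi&\Omega\\0&1-\Pi_\chi\end{pmatrix}.$$
Here $L_\chi$ is the inclusion and $R_\chi$ is the projection. This matrix is diagonalizable exactly when it is idempotent, that is, when $(1\otimes\Pi_\chi)\Omega=\Omega\Pi_\chi$.

The images and kernels of $\Pi_1$ and $\Pi_2$ are $G\oplus0$, $0\oplus G$, the diagonal, and the graph of $\Gamma$. So both conditions hold if and only if $\Omega=\Theta\oplus\Theta$ for some $\Theta:G\to K^\nu\otimes G$ with $\Theta\Gamma=(1\otimes\Gamma)\Theta$. Coprimality then gives $\Theta G_i\subseteq K^\nu\otimes G_i$.

*The third layer.* Take $V_3=F$ and let $R_3$ be the identity. Let $g_i$ be the first basis vector of $G_i\oplus0$, with coordinate functional $g_i^*$. Identify $K^\nu$ with $\langle g_1,\dots,g_\nu\rangle\subseteq F$. Set
$$X_3=Y_0\oplus0,\qquad L_3(z\otimes x)=\sum_ig_i^*(x)\,\Delta_iz.$$

Suppose all three matrices are diagonalizable. Then $L_3\Omega g_i\in\Delta_iK^\nu$ for each $i$. So $Y_3(\Omega)$ preserves $K^\nu$, and its restriction there is a diagonalizable completion of $Y$.

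Conversely, take a diagonalizable completion with parameters $z_i$, and define $\Theta x=z_i\otimes x$ for $x\in G_i$. Then $Y_1(\Omega)$ and $Y_2(\Omega)$ are idempotent, and $Y_3(\Omega)$ is the direct sum of that completion and a zero matrix.

The construction takes polynomial time, which proves the theorem. ∎
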